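\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\CP{\mathbb{CP}}
\def\dbar{\bar{\partial}}
\def\eps{\varepsilon}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cU{\mathcal{U}}
\def\cS{\mathcal{S}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\fm{\mathfrak{m}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]
\numberwithin{equation}{section}

\title{Symplectic maps to projective spaces of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
On any compact integral symplectic manifold we construct, for every $m$,
approximately holomorphic maps to $\CP^m$ whose fibers are
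pseudo-holomorphic and whose singularities are those of generic holomorphic
maps. This extends the results of Donaldson for $m=1$ and of Auroux for
$m=2$. It follows that every such manifold of dimension $2n$ is a branched
cover of $\CP^n$, and that Gompf's conjecture on hyperpencils holds in
dimensions $8$ and $10$, and in a weaker form in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected symplectic manifold $(X^{2n},\omega)$ for which
$[\omega]/2\pi$ is an integral class. Fix a compatible almost-complex
structure $J$, and a Hermitian line bundle $L$ carrying a connection with
curvature $-i\omega$. Since the work of Donaldson \cite{D1} it has been known
that the bundles $L^{\otimes k}$, $k\gg0$, have a large supply of
approximately holomorphic sections. Any $m+1$ of them define a map to $\CP^m$
away from their common zeros, and one would like this map to look like a
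generic linear system on a projective manifold.

For $m=1$ this is achieved by Donaldson's Lefschetz pencils \cite{D2}. For
$m=2$ it was achieved by Auroux, first for 4-manifolds (\cite{A1}, see also
\cite{AK}) and then in all dimensions (\cite{A2}, Theorem 4.1 and Proposition
4.2). For $m\ge 2n$ the map can be made an immersion, so that there are no
singularities to describe (\cite{A3}, see also \cite{MPS}). The introduction
of \cite{A2} predicts that holomorphic local models exist for all $n$ and $m$.
\medskip

Each of these constructions has two halves. In the first one, the holomorphic
part of the jet of the sections is made uniformly transverse to some
stratification. This half was carried out in complete generality in
\cite{A3}. The second half deals with the antiholomorphic part of the jet.
However small, this part cannot be neglected near a critical point: the map
$z\mapsto z^2+\eps\bar z$ has a circle of critical points and reverses the
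orientation inside it. When $m\le2$ it is enough to make the map holomorphic
near finitely many points and then to adjust it along a curve. For larger $m$
the critical set has many strata, some of positive dimension and carrying
moduli. The paper \cite{A3} leaves open the problem of obtaining topological
conjugacy to holomorphic models, and suggests making the map holomorphic in
the directions normal to each stratum. As far as we know the problem has
remained open for $3\le m<2n$. The same difficulty stands in the way of
Gompf's conjecture (\cite{G1}, Conjecture 1.2) that every integral symplectic
form arises, up to scale, from a hyperpencil, i.e.\ from a suitable map to
$\CP^{n-1}$. That conjecture was known for $n\le3$.

We solve the problem of local models for all $n$ and $m$ (Theorem
\ref{thm:main}). The maps that we obtain have pseudo-holomorphic fibers. Each
of their singularities is topologically conjugate to a topologically stable
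holomorphic germ, and in Mather's nice dimensions it is smoothly conjugate to
a stable one. A single sequence of sections $s_0,s_1,s_2,\dots$ has these
properties for all the maps $(s_0:\dots:s_m)$ at once, and the construction is
canonical up to deformation.
\medskip

The method does not proceed stratum by stratum. A fiber of a generic map has
only finitely many singular points, so each fiber separately can be made
holomorphic near its singularities, as in \cite{D2} and \cite{A1}. We do this
for all fibers at the same time, with a correction that depends smoothly on
the point $y\in\CP^m$ and, near the critical set, on nothing else. The new map
is then defined implicitly, by declaring the corrected fibers to be its level
sets. Cut-off functions are only differentiated in the $y$ direction, and
their effect on the differential is to compose it with an automorphism of the
tangent space of $\CP^m$. This does not change the kernel. Locally the new map
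is induced from a holomorphic family of singularities by a smooth map, and
classical singularity theory applies.

Several ingredients are borrowed. Transversality comes from \cite{A3}. The use
of partitions of unity on the base of a fibration goes back to Thurston
\cite{T} and is central in \cite{G1}. Replacing estimates by limits of
rescaled sections is a point of view emphasized by Mohsen \cite{Mo}. The
comparison of germs through a stratified unfolding is the method of Thom and
Mather \cite{GWPL}.
\medskip

The main result is stated in Section 2. Section 3 defines the genericity
condition to be imposed on jets. The maps are constructed in Section 4, and
their local models are obtained in Section 5. In Section 6 we apply the result
to branched covers of $\CP^n$ and to hyperpencils.

\section{Fiberwise holomorphic maps to $\CP^m$}

Let $g$ be the metric defined by $\omega$ and $J$, and put $\eps=k^{-1/2}$.
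Distances and derivatives on $X$ are measured with $g_k=kg$. A quantity is
{\em bounded} if it and each of its derivatives are bounded independently of
$k$, and it is $O(\eps)$ if it is $\eps$ times a bounded quantity. All
statements are meant for large $k$, and the index $k$ is usually omitted. We
write $i$ for the standard complex structure of $\C^n$ or $\CP^m$, and
$\omega_{FS}$ for the Fubini--Study form in the class $2\pi c_1(\cO(1))$.

\begin{defn}
A sequence of sections $s$ of $\C^{m+1}\otimes L^{\otimes k}$ is
{\em asymptotically holomorphic} if $s$ is bounded and $\dbar s=O(\eps)$. It
is {\em uniformly transverse to $0$} if, for some $\gamma>0$ independent of
$k$, $\nabla s$ has a right inverse of norm at most $1/\gamma$ wherever
$|s|\le\gamma$.
\end{defn}

Given $c\in X$ and a unitary frame of $T_cX$, the exponential map of $g_k$
gives a chart $\psi_c$, defined on a large ball of $\C^n$. Given also a unit
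vector in $L^{\otimes k}_c$, let $e_c$ be its extension by radial parallel
transport, multiplied by $e^{-|z|^2/4}$. We write $s=S_c(z)\,e_c$. In this
chart $J=i+O(\eps)$, and the connection form in the radial gauge is
$\frac14\sum(z_jd\bar z_j-\bar z_jdz_j)+O(\eps)$. The following standard facts
result (cf.\ \cite{D1}). In both of them derivatives with respect to $c$ are
included, the frames being moved by radial unitary parallel transport from a
nearby point $x$.

\smallskip
(C1) $\psi_c^{-1}(\psi_x(z))-\psi_c^{-1}(x)=z+O(\eps)$.

(C2) If $s$ is asymptotically holomorphic, then $S_c$ is bounded and
$\dbar S_c=O(\eps)$ on the ball $|z|\le3$.
\smallskip

\noindent
In particular, along any sequence of points $c$ with $k\to\infty$, a
subsequence of the $S_c$ converges smoothly to a holomorphic map. We call
such a map a {\em limit} of $s$. Local coordinates centered at $x$ are
{\em approximately holomorphic} if they differ from $\psi_x^{-1}$ by
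$O(\eps)$.

A {\em critical point} of a map is a point where its differential does not
have maximal rank. A holomorphic germ $F$ is {\em stable} (resp.\
{\em topologically stable}) if each holomorphic unfolding
$(z,u)\mapsto(F_u(z),u)$ is conjugate to $F\times\mathrm{Id}$ by germs of
biholomorphisms (resp.\ homeomorphisms) that preserve $u$.

\begin{defn}\label{def:fh}
Let $s$ be asymptotically holomorphic sections of
$\C^{m+1}\otimes L^{\otimes k}$, with zero set $Z$. The maps
$f=[s]:X-Z\to\CP^m$ are {\em fiberwise holomorphic} if:

$(1)$ $s$ is uniformly transverse to $0$;

$(2)$ there are a smooth almost-complex structure $J'=J+O(\eps)$ on $X$ and a
smooth complex structure $I=i+O(\eps)$ on the bundle $f^*T\CP^m$, equal to $i$
near $Z$, such that $df\circ J'=I\circ df$ everywhere on $X-Z$;

$(3)$ at each critical point $x$ there are approximately holomorphic
coordinates $z$, affine coordinates $y$ centered at $f(x)$, and holomorphic
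maps $G_y(z)$ depending smoothly on $y$, with $G_y-G_0=O(\eps)$, such that
near $x$
$$f(z)=y\iff G_y(z)=y;$$

$(4)$ the holomorphic germ $F=G_0$ is topologically stable, the origin is an
isolated critical point in its fiber, and in the coordinates of $(3)$ the germ
of $f$ is conjugate to $F$ by germs of homeomorphisms isotopic to the
identity.
\end{defn}

By $(1)$, the base locus $Z$ is a symplectic submanifold. The components of
$s$ in a local trivialization are part of a coordinate system near each point
of $Z$, and $f$ is the projectivization of these coordinates. By $(2)$, all
fibers are $J'$-holomorphic, hence symplectic, and
\begin{equation}\label{eq:tame}
f^*\omega_{FS}(v,J'v)>0\qquad\text{for all }v\notin\mathrm{Ker}\,df.
\end{equation}
By $(3)$, in one smooth chart around a critical point all the fibers are
complex analytic sets. By $(4)$ and compactness, each fiber contains finitely
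many critical points.

The {\em nice dimensions} are the pairs $(n,m)$ for which the unstable jets of
holomorphic maps $\C^n\to\C^m$ have codimension greater than $n$. They were
determined by Mather (\cite{M2}, see also \cite{MN}), and include all pairs
with $m\le5$ and all pairs with $m=n\le8$.

\begin{thm}\label{thm:main}
Let $N\ge n$. For $k\gg0$ there exist asymptotically holomorphic sections
$(s_0,\dots,s_N)$ of $\C^{N+1}\otimes L^{\otimes k}$ such that, for every
$1\le m\le N$, the maps $f_m=(s_0:\dots:s_m)$ are fiberwise holomorphic. If
$(n,m)$ is in the nice dimensions, the germs $F$ are stable and the
conjugacies in $(4)$ are diffeomorphisms.

Moreover, any two sequences given by the construction of \S4, possibly for
different choices of $J$, are joined for large $k$ by continuous families of
sections having all these properties for every value of the parameter.
\end{thm}

\begin{rem}
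For $m=2$ the stable germs are the fold and the cusp, and one recovers the two
models of \cite{A2}, in smooth coordinates, together with the Lefschetz pencil
$f_1$. The maps of \cite{A2} also satisfy general position conditions on the
{\em image} of the critical curve, which we do not discuss. In particular we
make no claim about the signs of its double points.
\end{rem}

\section{Generic jets}

\subsection{Holomorphic germs}
Let $\cO$ be the ring of holomorphic germs at $0\in\C^n$, and $\fm$ its
maximal ideal. For $F:(\C^n,0)\to(\C^m,0)$, let $T(F)\subset\cO^m$ be the
submodule generated by the $\partial F/\partial z_j$ and by the products
$F_a\cO^m$ with the components of $F$. Put $\tau(F)=\dim\cO^m/T(F)$. We use
the following classical facts (\cite{M1}, \cite{W}, \cite{MN}).

The inequality $\tau(F)\le\ell$ is a Zariski open condition on the
$(\ell+1)$-jet of $F$, and it implies $\fm^\ell\cO^m\subset T(F)$. It also
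implies that $F$ is a submersion at all points of $F^{-1}(0)-\{0\}$ near $0$.
By Tougeron's theorem, the codimension of the set of jets with $\tau>\ell$
tends to infinity with $\ell$. Finally, $F$ is stable if and only if
$T(F)+\C^m=\cO^m$. We fix $\ell\ge1$ such that $\{\tau>\ell\}$ has codimension
greater than $n$ for all $m\le N$, and we put $r=2\ell$.

Let $\cQ$ be the space of polynomial maps $\C^n\to\C^m$ of degree at most $r$,
and $\cQ_0$ the subspace of those vanishing at $0$. We write $j^r$ for the
Taylor polynomial at $0$. Let $\cU$ be the smooth variety of pairs $(z,Q)$
such that $Q(z)=0$ and the germ of $Q$ at $z$ has $\tau\le\ell$. Let
$\pi:\cU\to\cQ$ be the projection, and $\Sigma\subset\cU$ the set where
$dQ(z)$ is not surjective. Then $\pi$ is a submersion outside $\Sigma$, and
$\pi_{|\Sigma}$ has finite fibers.

Proper algebraic maps can be stratified compatibly with finitely many
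subvarieties (\cite{GM}, Part I, \S1.7). We apply this to a compactification
of $\pi$. We get finite algebraic Whitney stratifications of $\cU$ and $\cQ$
such that $\pi$ maps each stratum submersively to a stratum, and such that the
rank of $dQ(z)$ is constant on each stratum of $\cU$. Outside $\Sigma$ we
replace the strata by the sets $\pi^{-1}(S)-\Sigma$, where $S$ is a stratum of
$\cQ$. This only enlarges tangent spaces, so the Whitney conditions over the
strata of $\Sigma$ still hold; outside $\Sigma$ they hold because $\pi$ is a
submersion. Thom's condition $a_\pi$ holds as well: it is clear outside
$\Sigma$, and it is vacuous over the strata of $\Sigma$, on which $\pi$ is an
immersion. Thus $\pi$ is a Thom map.

Call $\cS$ this stratification of $\cQ$. Translations of $\C^n$ act on $\cU$
and $\cQ$ and commute with $\pi$, so each translate $\cS_a$, $a\in\C^n$, has
the same properties.

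\begin{defn}
A germ $F$ is {\em good} if $\tau(F)\le\ell$ and there exist an invertible
matrix $M\in GL_m(\cO)$ and a point $a\in\C^n$ such that the map
$$\C^m\to\cQ,\qquad y\mapsto j^r\bigl(M\cdot(F-y)\bigr)$$
is transverse to $\cS_a$ at $y=0$. This depends only on $j^rF$.
\end{defn}

\begin{lem}\label{lem:bad}
There is a closed algebraic subset $B_m\subset\cQ_0$ of codimension greater
than $n$, invariant under changes of coordinates in the source and target,
such that every germ $F$ with $j^rF\notin B_m$ has the following properties:

$(a)$ $\tau(F)\le\ell$;

$(b)$ either $dF(0)$ has maximal rank, or $F$ becomes good after a change of
coordinates;

$(c)$ $F$ is stable if $(n,m)$ is in the nice dimensions;

$(d)$ $dF(0)$ has rank at least $m-1$ if $m=n-1$ and $n\le5$.
\end{lem}

\begin{proof}
Let $A\subset\cQ_0$ be the set of non-submersive jets with $\tau\le\ell$. We
show that the jets in $A$ which are not good have codimension greater than $n$
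in $\cQ_0$. All the sets considered below are constructible.

For $Q\in A$, let $d(Q)$ be the minimum over $a$ of the codimension of the
stratum of $\cS_a$ through $Q$. The map $(a,Q)\mapsto Q(\cdot-a)$ has finite
fibers on $\C^n\times A$, because $\pi_{|\Sigma}$ does. It sends
$\C^n\times\{d\ge q\}$ into the union of the strata of $\cS$ of codimension at
least $q$. Since $\dim\cQ_0=\dim\cQ-m$, the set $\{d\ge q\}$ has codimension
at least $q+n-m$ in $\cQ_0$.

The group $\cG$ of $r$-jets of invertible matrices acts on $A$ by
multiplication. Let $A_q$ be the union of the orbits on which the minimum of
$d$ equals $q$. Its codimension is at least $q+n-m$, which suffices if $q>m$.
If $q\le m$, choose in a given orbit a jet $Q$ lying on a stratum $S$ of
codimension $q$ of some $\cS_a$. For $M\in\cG$, the jet $j^r(M^{-1}Q)$ is good
as soon as the $m$ columns of $M$ span $\cQ/T_QS$. These columns range over an
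open subset of $\cQ^m$, so the exceptional $M$ have codimension at least
$m-q+1$ in $\cG$. All the fibers of the action map $\cG\times A_q\to A_q$ are
isomorphic to $\cG$. Hence the jets of $A_q$ that are not good have
codimension at least $m-q+1$ in $A_q$, and at least $n+1$ in $\cQ_0$.

Add to these jets the ones violating $(a)$, $(c)$ or $(d)$; the last kind has
codimension $6>n$. Let $B'$ be the Zariski closure of the union. We take for
$B_m$ the intersection of the images of $B'$ under all changes of coordinates.
\end{proof}

\subsection{Estimated transversality}
For a map $S$ with values in $\C^{N+1}$, write $S^{(m)}=(S_0,\dots,S_m)$. Let
$\cB$ be the Zariski closure of the set of $r$-jets of holomorphic maps
$S:\C^n\to\C^{N+1}$ such that, for some $1\le m\le N$, one of the following
holds:

-- $S^{(m)}(0)\ne0$ and the jet of $[S^{(m)}]$ lies in $B_m$;

-- $S^{(m)}(0)=0$ and $dS^{(m)}(0)$ is not surjective.

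\noindent
The set $\cB$ depends only on $n$ and $N$, and is fixed from now on. It has
codimension greater than $n$. It is invariant under changes of coordinates in
$\C^n$ and under multiplication by non-vanishing functions. It therefore
defines a subset, also called $\cB$, of the bundle of holomorphic $r$-jets of
$\C^{N+1}\otimes L^{\otimes k}$.

\begin{defn}
An asymptotically holomorphic sequence $s$ is {\em generic} if its holomorphic
$r$-jet stays at a distance from $\cB$ that is bounded below independently of
$k$.
\end{defn}

The holomorphic jet of $s$ at $c$ agrees up to $O(\eps)$ with that of $S_c$ at
$0$. So the $r$-jet at $0$ of any limit of a generic sequence lies outside
$\cB$.

\begin{thm}[Auroux \cite{A3}]\label{thm:trans}
Any asymptotically holomorphic sequence can be made generic by an
asymptotically holomorphic perturbation of arbitrarily small $C^{r+1}$ norm.
The same holds for continuous families $(J_t,s_t)_{t\in[0,1]}$, with a
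perturbation continuous in $t$ and with constants independent of $t$.
\end{thm}

This is a special case of Theorems 1.1 and 3.2 of \cite{A3}, which give
uniform transversality to stratifications of jet bundles. By Proposition 3.1
of that paper they apply to an invariant algebraic Whitney stratification of
$\cB$. All the strata have codimension greater than $n$, so uniform
transversality to them means staying away from them.

\section{Construction of the maps}

We now prove Theorem \ref{thm:main}, except for the statements on conjugacy
and stability, which are the subject of \S5. Start with a generic sequence $s$,
given by Theorem \ref{thm:trans}, and let $f_m=[s^{(m)}]$. We shall change $s$
by $O(\eps)$. By the definition of $\cB$, each $s^{(m)}$ is uniformly
transverse to $0$, so property $(1)$ will hold. In particular $|s^{(m)}|$ is
bounded below when $m\ge n$.

Let $\delta_m$ be the sum of the squared moduli of the maximal minors of the
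$(m+1)\times(n+1)$ matrix $(s^{(m)},\partial s^{(m)})$, in unitary frames. It
is a bounded smooth function on $X$, with the following properties.

\smallskip
(D1) Where $\delta_m$ is small, $|s^{(m)}|$ is bounded below. This follows
from uniform transversality to $0$.

(D2) Where $\delta_m$ and $|s^{(m)}|$ are bounded below, $\partial f_m$ has a
bounded right inverse (if $m\le n$) or left inverse (if $m\ge n$).

(D3) $\delta_m\le C\delta_j$ for $j\le m\le n$, and $\delta_n\le\delta_m$ for
$m\ge n$. Thus $\delta_n\le C\delta_m$ for all $m$.
\smallskip

We denote by $p_m$ the projection onto the first $m+1$ homogeneous
coordinates, from a projective space of any larger dimension.
\medskip

{\bf Step 1: local holomorphic approximations.}
For $c\in X$, let $P_c$ be the orthogonal projection of $S_c$, in $L^2$ of the
ball $|z|<3$, onto the polynomials in $z$ of degree at most $k$. We claim that
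$P_c-S_c=O(\eps)$ on $|z|\le2$.

Let $\Pi$ be the projection onto all holomorphic functions. Then
$S_c-\Pi S_c$ is the solution of least norm of $\dbar v=\dbar S_c$. By (C2)
and H\"ormander's estimate \cite{H} its $L^2$ norm is at most $C\eps$, and
interior elliptic estimates make it $O(\eps)$ on $|z|\le2$. Homogeneous
polynomials of different degrees are orthogonal, so $P_c$ is the Taylor
polynomial of $\Pi S_c$. The remainder is exponentially small in $k$ on
$|z|\le2$. The projections are linear and independent of $c$, so the same
argument applies to derivatives in $c$.

The projections commute with unitary changes of frame. Hence the local section
$s^c=(P_c\circ\psi_c^{-1})\,e_c$ depends only on $c$, and
\begin{equation}\label{eq:h}
h(x,c):=s^c(x)-s(x)=O(\eps)\qquad\text{for }d(x,c)<2,
\end{equation}
with derivatives in both variables. The maps $[(s^c)^{(m)}]$ are holomorphic
for the flat complex structure $J^c=(\psi_c)_*i$.
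\medskip

{\bf Step 2: the critical points of a fiber form small clusters.}
For $m\le n$, $y\in\CP^m$ and small $\eta>0$, put
$$K_m(y,\eta)=\{x\in X,\ \delta_m(x)\le\eta,\ d(f_m(x),y)\le2\eta\}.$$
An {\em $\eta$-chain} is a finite sequence of points in which consecutive
points are at distance at most $\eta$.

\begin{lem}\label{lem:chain}
For every $0<\rho\le\frac12$ and every sufficiently small $\eta>0$, the
following holds for large $k$: for all $y$, two points joined by an
$\eta$-chain in $K_m(y,\eta)$ are at distance at most $\rho$.
\end{lem}

\begin{proof}
Otherwise there are sequences $\eta_\nu\to0$ and $k_\nu\to\infty$, and
$\eta_\nu$-chains in $K_m(y_\nu,\eta_\nu)$ that start at points $x_\nu$ and
leave the ball of radius $\rho$ around $x_\nu$. Stop each chain at its first
exit and view it in the chart $\psi_{x_\nu}$. Along a subsequence,
$S_{x_\nu}$ converges to a limit $S$, and the chains converge in the Hausdorff
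topology to a compact connected set $\Gamma$. This set contains $0$ and meets
the sphere $|z|=\rho$. By (D1), $S^{(m)}$ does not vanish on $\Gamma$. The map
$[S^{(m)}]$ is constant on $\Gamma$ and critical at every point of $\Gamma$.
But its jet at $0$ is not in $B_m$. By Lemma \ref{lem:bad}$(a)$, the origin is
an isolated critical point in its fiber, a contradiction.
\end{proof}

{\bf Step 3: choice of centers.}
We want to approximate $s$ near $x$ by $s^c$, for a center $c$ that is close
to $x$ but locally depends only on the fiber through $x$. Let
$$\Omega_m(\eta)=\{(x,y)\in X\times\CP^m,\ \delta_m(x)<\eta,\
d(y,f_m(x))<\eta\}.$$
Say that a map $c(x,y)$ is {\em $j$-basic} at a point if, near that point, it
is a smooth function of $p_j(y)$ alone.

\begin{defn}
A {\em center function} is a bounded smooth map $c(x,y)\in X$, defined for
$\delta_n(x)<\eta$ and $y\in\CP^N$ with $d(y,f_N(x))<\eta$, such that
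$d(c(x,y),x)<1$, and such that for each $m$ the map $c$ is $m$-basic wherever
$\delta_m(x)<\eta'$. Here $\eta,\eta'>0$ are independent of $k$, and
``bounded'' refers to the derivatives of $c$.
\end{defn}

We use Riemannian centers of mass. For large $k$, the center of mass of
weighted points in a ball of radius at most $1$ lies in that ball, and is a
smooth function of the points and weights with uniformly bounded derivatives.

Fix $m\le n$ and $\rho\le\frac12$, and take $\eta$ as in Lemma
\ref{lem:chain}. Choose a finite partition of unity $(u_\beta)$ on $\CP^m$,
independent of $k$, with $u_\beta$ supported in the open ball of radius $\eta$
around a point $y_\beta$. Divide $K_m(y_\beta,\eta)$ into classes of points
joined by $\eta$-chains, and choose one point in each class. For
$x\in K_m(y_\beta,\eta)$, let $a_\beta(x)$ be the chosen point of its class.
The map $a_\beta$ is locally constant and $d(a_\beta(x),x)\le\rho$.

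If $(x,y)\in\Omega_m(\eta)$ and $y\in\mathrm{supp}\,u_\beta$, then $x$ is an
interior point of $K_m(y_\beta,\eta)$. So we can define $b_m(x,y)$ on
$\Omega_m(\eta)$ as the center of mass of the points $a_\beta(x)$ with weights
$u_\beta(y)$. This map is bounded, it is $m$-basic everywhere, and
$d(b_m(x,y),x)\le\rho$.

We combine these maps by induction on $m$. We construct bounded maps $c_m$ on
$\Omega_m(\eta_m)$, within distance $\frac12$ of $x$, which are $m$-basic
everywhere and are $j$-basic, for $j<m$, wherever $\delta_j(x)$ is smaller
than a constant. Take $c_1=b_1$, with $\rho=\frac12$. Given $c_{m-1}$, let
$\theta:X\to[0,1]$ be a smooth function of $\delta_{m-1}$, equal to $1$ where
$\delta_{m-1}\le\eta_{m-1}/3$ and to $0$ where
$\delta_{m-1}\ge\eta_{m-1}/2$. Choose $\rho$ so small that $\delta_{m-1}$
varies by less than $\eta_{m-1}/6$ over a distance $\rho$. Construct $b_m$ on
$\Omega_m(\eta_m)$ for this $\rho$. By (D1), we may take $\eta_m$ so small
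that $(x,p_{m-1}y)\in\Omega_{m-1}(\eta_{m-1})$ whenever
$(x,y)\in\Omega_m(\eta_m)$ and $\delta_{m-1}(x)<\eta_{m-1}$.

Let $c_m(x,y)$ be the center of mass of $c_{m-1}(x,p_{m-1}y)$ and $b_m(x,y)$,
with weights $\theta(b_m(x,y))$ and $1-\theta(b_m(x,y))$. The first weight
vanishes when $\delta_{m-1}(x)\ge2\eta_{m-1}/3$, so $c_m$ is well defined and
smooth. Both points and both weights are $m$-basic, hence so is $c_m$. Where
$\delta_{m-1}(x)<\eta_{m-1}/6$ we have $c_m=c_{m-1}$, and by (D3) this gives
the remaining property.

Finally, $c(x,y)=c_n(x,p_ny)$ is a center function for $\eta$ small enough,
since an $n$-basic map is $m$-basic for all $m\ge n$.
\medskip

{\bf Step 4: the correction.}
Let $c$ be any center function. Let $\chi:X\to[0,1]$ be a bounded smooth
function, supported in $\{\delta_n<\eta\}$ and equal to $1$ where $\delta_n$
is smaller than some constant. For $x\in X$ and $d(y,f_N(x))<\eta$, put
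$$\Phi(x,y)=\bigl[\,s(x)+\chi(x)\,h(x,c(x,y))\,\bigr]\in\CP^N.$$
By \eqref{eq:h} and the lower bound on $|s|$, the map $\Phi(x,y)$ differs from
$f_N(x)$ by $O(\eps)$, derivatives in $y$ included. For large $k$ the map
$y\mapsto\Phi(x,y)$ is therefore a contraction of the ball of radius $\eta$
around $f_N(x)$ into a smaller concentric ball. Let $\tilde f_N(x)$ be its
unique fixed point. By the implicit function theorem $\tilde f_N$ is smooth
and differs from $f_N$ by $O(\eps)$. Define
$$\tilde s(x)=s(x)+\chi(x)\,h\bigl(x,c(x,\tilde f_N(x))\bigr).$$
Then $\tilde s-s=O(\eps)$ and $[\tilde s]=\tilde f_N$. These are the sections
of Theorem \ref{thm:main}. They are asymptotically holomorphic and generic. We
write $\tilde f_m=[\tilde s^{(m)}]$.

Fix $m$. By (D3) there is a constant $\kappa>0$ such that, on
$U=\{\delta_m<\kappa\}$, we have $\chi=1$ and $c$ is $m$-basic. By (1) and
(D2), all critical points of $\tilde f_m$ lie in $\{\delta_m<\kappa/4\}$ for
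large $k$. Near a point of $U$, write $c=\bar c(p_my)$ and put
$\Gamma(x,y)=[(s^{\bar c(y)})^{(m)}(x)]$ for $y\in\CP^m$. Then
\begin{equation}\label{eq:impl}
\tilde f_m(x)=\Gamma(x,\tilde f_m(x)),\qquad \Gamma(x,y)-f_m(x)=O(\eps).
\end{equation}
Since $\partial_y\Gamma$ is small, $\tilde f_m(x)$ is locally the only
solution $y$ of $y=\Gamma(x,y)$. Here and below $\partial_x$ and $\partial_y$
denote real partial differentials.
\medskip

{\bf Step 5: property $(3)$.}
Let $x_0$ be a critical point of $\tilde f_m$. Take affine coordinates $y$
centered at $\tilde f_m(x_0)$, obtained from the standard ones by a unitary
transformation. Transport the frames from $x_0$ to the points $\bar c(y)$, and
put
$$\zeta_y(x)=\psi_{\bar c(y)}^{-1}(x)-\psi_{\bar c(y)}^{-1}(x_0),\qquad
P^y(z)=P^{(m)}_{\bar c(y)}\bigl(z+\psi_{\bar c(y)}^{-1}(x_0)\bigr).$$
Then $P^y$ is a polynomial map of degree at most $k$ that depends smoothly on
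$y$. With $G_y=[P^y]$ we have $\Gamma(x,y)=G_y(\zeta_y(x))$. By (C1),
$\zeta_y=\psi_{x_0}^{-1}+O(\eps)$, derivatives in $y$ included. It follows
that $z=\zeta_{\tilde f_m(x)}(x)$ defines approximately holomorphic
coordinates at $x_0$. In these coordinates \eqref{eq:impl} becomes
$$\tilde f_m(z)=y\iff G_y(z)=y,\qquad G_y=[S_{x_0}^{(m)}]+O(\eps).$$
This proves $(3)$. It also gives the following two facts, to be used in \S5.

\smallskip
$(3')$ $G_y=[P^y]$, where $P^y$ depends smoothly on $y$ in a
finite-dimensional space of polynomial maps. The $r$-jets of the germs $F=G_0$
are bounded, and all their limit points as $k\to\infty$ lie outside $B_m$.
\medskip

{\bf Step 6: property $(2)$.}
Differentiating \eqref{eq:impl} gives, on $U$,
$$d\tilde f_m=(1-\partial_y\Gamma)^{-1}\circ\partial_x\Gamma .$$
The map $\partial_x\Gamma$ is complex linear from $J^c$ to $i$, where
$c=c(x,\tilde f_N(x))$. So $(2)$ holds over $U$ for the smooth structures
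\begin{equation}\label{eq:JI}
J^c=J+O(\eps)\qquad\text{and}\qquad
(1-\partial_y\Gamma)^{-1}\,i\,(1-\partial_y\Gamma)=i+O(\eps).
\end{equation}
Using a cut-off function of $\delta_m$, extend them from
$\{\delta_m\le\kappa/2\}$ to global structures $J_1=J+O(\eps)$ and
$I=i+O(\eps)$, equal to $J$ and $i$ outside $U$.

The rest is linear algebra. Write a real linear map as $A+e$, with $A$ complex
linear and $e=O(\eps)$ antilinear. If $A$ has the bounded right inverse
$R=A^*(AA^*)^{-1}$, then $A+e=A(1+Re)$. This map becomes complex linear when
the structure of the source is conjugated by $1+Re$. If $A$ has the bounded
left inverse $R=(A^*A)^{-1}A^*$, then $A+e=(1+eR)A$, and one conjugates the
structure of the target. Nothing changes where $e=0$.

If $m<n$, we first apply this to $\nabla\tilde s^{(m)}$ on a set
$\{|\tilde s^{(m)}|<\gamma\}$ disjoint from $U$, cutting off $Re$ outside
$\{|\tilde s^{(m)}|\le\gamma/2\}$. On this smaller set $d\tilde f_m$, which is
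the composition of $\nabla\tilde s^{(m)}$ with a complex linear map, is now
complex linear. Then, for any $m$, we apply the same device to $d\tilde f_m$
on the region $\{|\tilde s^{(m)}|\ge\gamma/4,\ \delta_m\ge\kappa/4\}$, where
(D2) holds. (If $m\ge n$ we take $\gamma<\inf|\tilde s^{(m)}|$.) The
antilinear part vanishes near the boundary of this region, so the resulting
structures are smooth. They satisfy $(2)$ everywhere. If $m\le n$, only the
structure on $X$ needs to be modified.
\medskip

{\bf Uniqueness.}
The section $\tilde s$ is determined by $J$, $s$, $c$ and $\chi$, and depends
continuously on them. First fix $J$ and $s$, and consider two pairs
$(c,\chi)$. Linear interpolation lets us replace both cut-off functions by a
common one, supported where both center functions are defined. The geodesic
interpolation between the two center functions then consists of center
functions, with uniform constants. So the two corrected sections are joined
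by a path of corrected sections.

Next, let $(J_0,s^0)$ and $(J_1,s^1)$ be two generic sequences. Join them by
shrinking $s^0$ to zero, moving $J_0$ to $J_1$, and then growing $s^1$. By
Theorem \ref{thm:trans} this family has a small perturbation which is generic
with uniform constants. If the perturbation is small enough, its end points
are joined to $s^0$ and $s^1$ by segments of generic sequences. We obtain a
generic family $(J_t,s^t)$ from $s^0$ to $s^1$.

The proof of Lemma \ref{lem:chain} allows $t$ to vary along the sequence, so
the constants in Steps 1--6 can be taken independent of $t$; the same will be
true in \S5. For fixed $k$, a pair $(c,\chi)$ constructed in Steps 3 and 4 for
the value $t_0$, with $\chi$ supported in $\{\delta_n<\eta/3\}$, remains
admissible for $t$ near $t_0$ after halving $\eta$ and $\eta'$. Subdivide
$[0,1]$ into intervals on each of which one pair is used, and change the pair
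at the division points as in the previous paragraph. This gives the required
family. \qed

\section{The topology of the singularities}

The following proposition completes the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:models}
Let $f$ be a sequence of maps satisfying $(3)$ and $(3')$. Then, for large
$k$, property $(4)$ holds at every critical point. Moreover, the germ of $f$
is smoothly equivalent to the pull-back of $\pi:\cU\to\cQ$ by a smooth germ
$\lambda:(\C^m,0)\to\cQ$ transverse to some $\cS_a$. In the nice dimensions,
$F$ is stable and $f$ is conjugate to it by diffeomorphisms.
\end{prop}

Here the pull-back by $\lambda$ is the germ at $(0,0)$ of the projection
$(w,y)\mapsto y$ on the manifold
$Y_\lambda=\{(w,y),\ \lambda(y)(w)=0\}$. We need two classical theorems.

\smallskip
{\em Versality} (\cite{W}, \cite{MN}). Let $F_v$ be a holomorphic unfolding of
$F=F_0$ whose first derivatives in $v$ span $\cO^m/T(F)$. Then any holomorphic
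unfolding $H_u$ of $F$ can be written
\begin{equation}\label{eq:versal}
W_u\cdot H_u=F_{\Lambda(u)}\circ\phi_u .
\end{equation}
Here $\Lambda$, the invertible matrices $W_u(z)$ and the local biholomorphisms
$\phi_u$ are holomorphic in $u$, with $\Lambda(0)=0$, $W_0=1$ and
$\phi_0=\mathrm{Id}$. One may prescribe for $d\Lambda(0)$ any linear map for
which $H_u$ and $F_{\Lambda(u)}$ have the same first derivatives modulo
$T(F)$. (For this last point, induce both unfoldings from a miniversal one.
The inducing map of $F_v$ is a submersion, so the inducing map of $H_u$ can be
lifted through it with any compatible derivative.)

\smallskip
{\em Thom's second isotopy lemma}, in local form (\cite{GWPL}, Chapter II).
Let $\lambda_u:\C^m\to\cQ$ be a smooth family of germs, with $\lambda_0$
transverse at $0$ to $\cS_a$. Then the pull-backs of the Thom map $\pi$ by the
$\lambda_u$ form a topologically trivial family near $u=0$. If $\lambda_u(0)$
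is constant, the trivialization can be chosen to preserve the base points.

\begin{lem}\label{lem:trunc}
Let $H_u$ be a holomorphic unfolding of a germ with $\tau(H_0)\le\ell$. Then
$W_u\cdot H_u=\Lambda(u)\circ\phi_u$, with $W_u$ invertible, $\phi_u$ a local
biholomorphism, $\phi_0(0)=0$, and with a holomorphic map $\Lambda$ into $\cQ$
that agrees with $u\mapsto j^rH_u$ to first order at $u=0$.
\end{lem}

\begin{proof}
Put $Q=j^rH_0$ and $Q_t=Q+t(H_0-Q)$. The generators of $T(Q_t)$ and $T(H_0)$
differ by elements of $\fm^r\cO^m\subset\fm\,T(H_0)$. By Nakayama's lemma,
applied with the parameter $t$, these modules are equal. Since $r=2\ell$, we
get $\partial_tQ_t\in\fm^{\ell+1}T(Q_t)$. Integrating this relation gives a
change of coordinates and an invertible matrix, both congruent to the identity
modulo $\fm^{\ell+1}$, which transform $H_0$ into $Q$. They change the
derivatives $\partial H_u/\partial u_j$ at $u=0$ by elements of
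$\fm^{\ell+1}\cO^m\subset T(Q)$. So do the truncations $j^r$. The space $\cQ$
surjects onto $\cO^m/T(Q)$, and the lemma follows from versality applied to
the unfolding of $Q$ by all of $\cQ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:models}]
Suppose the statement fails at a sequence of critical points with
$k\to\infty$. By $(3')$ we may assume that the jets $j^rF$ converge to a jet
$F_\infty\notin B_m$, which does not have maximal rank. For large $k$ we have
$\tau(F)\le\ell$, so $0$ is an isolated critical point in its fiber.

By Lemma \ref{lem:bad}, a change of coordinates independent of $k$ makes
$F_\infty$ good, for some matrix $M$ and some $\cS_a$. This change preserves
the form of $(3)$. Let $G(z,P)$ be the expression of $[P]$ in the new
coordinates. It is holomorphic in $(z,P)$, and $G_y=G(\cdot,P^y)$. Apply Lemma
\ref{lem:trunc} to the holomorphic unfolding
$$H_{y,P}(z)=M(z)\cdot\bigl(G(z,P)-y\bigr),$$
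with parameters near $(0,P^0)$. For $t\in[0,1]$ put
$$P^{y,t}=P^0+t(P^y-P^0),\qquad \lambda_t(y)=\Lambda(y,P^{y,t}),$$
and let $f^t$ be the germ defined implicitly by $y=G(z,P^{y,t})$. Then $f^0=F$
and $f^1=f$. The map $(z,y)\mapsto(\phi_{y,P^{y,t}}(z),y)$ identifies the
graph of $f^t$ with $Y_{\lambda_t}$, smoothly in $t$. So $f^t$ is the
pull-back of $\pi$ by $\lambda_t$.

The point $\lambda_t(0)=j^r(MF)$ does not depend on $t$, and converges to
$j^r(MF_\infty)$ as $k\to\infty$. By Lemma \ref{lem:trunc} and $(3)$,
$$d\lambda_t(0)\,v=-j^r(Mv)+t\,j^r\bigl(M\cdot\partial_yG_y(v)\bigr)
=-j^r(Mv)+O(\eps).$$
The limit $v\mapsto-j^r(Mv)$ is transverse to the stratum of $\cS_a$ through
$j^r(MF_\infty)$. By Whitney's condition (a), for large $k$ all the
$\lambda_t$ are transverse at $0$ to $\cS_a$. The isotopy lemma and the
compactness of $[0,1]$ now give a continuous family of conjugacies between
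$f^0$ and $f^t$, starting at the identity.

If $F_u$ is a holomorphic unfolding of $F$, apply Lemma \ref{lem:trunc} to
$M\cdot(F_u-y)$. This exhibits $F_u$ as the pull-back of $\pi$ by a family of
maps $\lambda_u$, with $d\lambda_0(0)v=-j^r(Mv)$. By the isotopy lemma the
unfolding is topologically trivial. So $F$ is topologically stable.

Finally, assume that $(n,m)$ is nice. Then $F_\infty$ is stable, so the linear
map $(\xi,W,v)\mapsto dF\cdot\xi+W\cdot F+v$, with $v\in\C^m$, is onto
$\cO^m/\fm^{\ell+1}\cO^m$ when $F=F_\infty$. For large $k$ it remains onto,
with a uniformly bounded right inverse. Hence $F$ is stable, and
$\partial_yG_y$ is congruent modulo $T(F)$ to a constant of size $O(\eps)$. We
apply versality to induce $G(\cdot,P)-y$ from the unfolding $F-v$, choosing
$d\Lambda(0)$ to be the identity on the $y$ directions and to be given by this
right inverse on the $P$ directions. Then
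$\lambda_t(y)=\Lambda(y,P^{y,t})$ has differential $1+O(\eps)$ at $0$, so it
is a local diffeomorphism of $\C^m$. By \eqref{eq:versal}, the graph of $f^t$
is identified with $\{(w,y),\ F(w)=\lambda_t(y)\}$, which is a graph over $w$.
This is a smooth conjugacy between $f^t$ and $F$.

Thus all the conclusions hold for large $k$ along our sequence, which is a
contradiction.
\end{proof}

\section{Branched covers and hyperpencils}

From now on $f_m$ denotes the maps given by Theorem \ref{thm:main}, for large
$k$. Note that $f_m^*\cO(1)\cong L^{\otimes k}$ away from the base locus.

\subsection{Branched covers of $\CP^n$}
The following result extends to all dimensions the theorem of \cite{A1} on
4-manifolds.

\begin{cor}
The map $f=f_n:X\to\CP^n$ is a branched covering of degree
$k^n\int_Xc_1(L)^n$: near each point it is conjugate, by
orientation-preserving homeomorphisms, to a finite holomorphic germ. For
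$n\le8$ the conjugacy is smooth and the germ is stable.

There exist exact $2$-forms $\alpha$ on $X$ that are positive on all complex
lines in the spaces $\mathrm{Ker}\,df$. For any such form and all small $t>0$,
the form $f^*\omega_{FS}+t\alpha$ is symplectic and isotopic to $k\omega$.
\end{cor}

\begin{proof}
The base locus is empty. At regular points $f$ preserves the orientation, by
$(2)$. At critical points the model $F:\C^n\to\C^n$ has $\tau(F)<\infty$, so
it is finite. This gives the first part.

The form $k\omega-f^*\omega_{FS}$ is exact, and it is positive on the
$J'$-complex lines in $\mathrm{Ker}\,df$. For any $\alpha$ with these
properties, $\alpha(v,J'v)>0$ on a neighborhood of $\mathrm{Ker}\,df$ in the
unit sphere bundle of $X$. Outside this neighborhood $f^*\omega_{FS}(v,J'v)$
is bounded below, by \eqref{eq:tame}. So $f^*\omega_{FS}+t\alpha$ tames $J'$
for small $t$. The form $k\omega$ is cohomologous to it and also tames $J'$.
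Moser's theorem applies to the segment joining them.
\end{proof}

Thus the covering, together with the complex structures on the kernels of its
differential, determines $\omega$ up to isotopy.

\subsection{Hyperpencils}
Let $n\ge2$. Following Gompf (\cite{G1}, Definition 2.4), a {\em hyperpencil}
is a smooth map $f:X-Z\to\CP^{n-1}$, with $Z$ finite, satisfying the
conditions below.

\smallskip
(H1) Near each point of $Z$, in a suitable oriented chart, $f$ is the
projectivization $\C^n-\{0\}\to\CP^{n-1}$.

(H2) Each critical point $x$ is {\em wrapped}: the limits at $x$ of vectors in
the kernels of $df$ at regular points span a subspace of real codimension at
most $2$ in $\mathrm{Ker}\,df_x$.

(H3) The closure of each fiber contains finitely many critical points, and
each component of their complement in it meets $Z$.

(H4) Near each critical point there is a continuous almost-complex structure
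$J'$ which is {\em $f$-tame}, i.e.\ satisfies \eqref{eq:tame}, and is moreover
{\em $f$-compatible}, i.e.\ leaves $f^*\omega_{FS}$ invariant.
\smallskip

Gompf associates to a hyperpencil an isotopy class $\Omega(f)$ of symplectic
forms (\cite{G1}, Lemma 2.10 and Theorem 2.11). It is the class of any
symplectic form which represents $f^*c_1(\cO(1))$ and tames an almost-complex
structure on $X$ that is $f$-tame and $f$-compatible on $X-Z$. He conjectures
that all large multiples of an integral symplectic form are obtained in this
way.

\begin{thm}\label{thm:hyper}
For every $n\ge2$ and $k\gg0$, the map $f=f_{n-1}$ satisfies {\rm (H1), (H2)}
and {\rm (H3)}, and there is a global smooth $f$-tame almost-complex structure
tamed by $\omega$. If $n\le5$, then $f$ is a hyperpencil and $\Omega(f)$ is the
isotopy class of $k\omega/2\pi$. In particular Gompf's conjecture holds in
dimensions at most $10$.
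\end{thm}

\begin{proof}
Condition (H1) and the existence of an $f$-tame structure follow from $(1)$
and $(2)$.

We have already seen that each fiber has finitely many critical points.
Suppose that a component as in (H3) misses $Z$. Its closure is a compact
$J'$-holomorphic curve in $X-Z$, which by $(3)$ is a union of analytic
branches near each critical point. The integral of $\omega$ over its
normalization is positive. This is impossible, because $L^{\otimes k}$ is
trivial on the fibers of $f$ in $X-Z$. So (H3) holds.

Condition (H2) is invariant under diffeomorphisms, so by Proposition
\ref{prop:models} we may check it on $Y_\lambda$. The kernel of the projection
at $(w,y)$ is the kernel of the complex matrix $D(w,y)=d(\lambda(y))(w)$. Since
$\lambda$ is transverse to the strata of $\cQ$, and the strata of $\cU$
submerse onto these, the natural map $Y_\lambda\to\cU$ is transverse to the
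strata of $\cU$. The map $(z,Q)\mapsto dQ(z)$ is a submersion on $\cU$, and
the rank is constant on strata. Hence $D$ is transverse at the origin to the
set of matrices having the same rank as $D_0=D(0,0)$. In other words, the
Schur complement of an invertible block of $D_0$ of maximal size defines a
submersion
$$(Y_\lambda,0)\to\bigl(\mathrm{Hom}_\C(\mathrm{Ker}\,D_0,
\mathrm{Coker}\,D_0),0\bigr).$$
Any complex line in $\mathrm{Ker}\,D_0$ is the kernel of a surjective element
$E$ of this space. Choose points tending to the origin at which the Schur
complement is a nonzero multiple of $E$. They are regular points, and the
kernels there converge to the given line. So every vector of
$\mathrm{Ker}\,D_0$ is a limit, and (H2) holds.

Now let $n\le5$ and $m=n-1$. We repeat Step 6 of \S4, starting with a better
choice of structures on $U$. By Lemma \ref{lem:bad}$(d)$ and compactness, if
$\kappa$ is small then, over $U$, the differential $df$ has $m-1$ complex
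singular values bounded below, and the last one is much smaller. Here we use
the complex structures \eqref{eq:JI}. The corresponding spectral subspaces are
smooth complex subbundles $V\subset TX$ and $V'\subset f^*T\CP^m$ of rank
$m-1$, and $df:V\to V'$ has a bounded inverse. Let $V''$ be the
$\omega_{FS}$-orthogonal complement of $V'$. It has real rank $2$, and
$$TX=V\oplus df^{-1}(V''),\qquad f^*T\CP^m=V'\oplus V''.$$

On $V'$, replace the complex structure by the $\omega_{FS}$-compatible one
obtained from it by polar decomposition, and transport the result to $V$ by
$df$. On $df^{-1}(V'')$ and $V''$, take the complex structures of the
quotients $TX/V$ and $f^*T\CP^m/V'$. The map $df$ is complex linear on each
summand. The structure on $V''$ is compatible with $\omega_{FS}$, because
$V''$ has real rank $2$ and the orientations agree. The new structures differ
from \eqref{eq:JI} by $O(\eps)$, since both splittings are within $O(\eps)$ of
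complex orthogonal ones.

We can now extend the structure on $f^*T\CP^m$ through
$\omega_{FS}$-compatible structures. The rest of Step 6 modifies only the
structure on $X$. We obtain $J'=J+O(\eps)$ and an $\omega_{FS}$-compatible $I$
with $df\circ J'=I\circ df$. So $J'$ is $f$-compatible on $X-Z$, and (H4)
holds. The form $k\omega/2\pi$ tames $J'$ and represents $f^*c_1(\cO(1))$, so
it lies in $\Omega(f)$.
\end{proof}

Any symplectic form can be perturbed and rescaled to an integral one. Combined
with \cite{G1}, Theorem \ref{thm:hyper} therefore shows that a closed manifold
of dimension at most $10$ is symplectic if and only if it carries a
hyperpencil.

\begin{rem}
For $n\ge6$ we have not proved Gompf's conjecture in its original form. The
one missing property is $f$-compatibility near the points where
$\mathrm{Coker}\,df$ has complex dimension at least $2$. What Theorem
\ref{thm:hyper} and property $(2)$ provide in all dimensions is the variant
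described in Remarks 2.5(c) and (e) of \cite{G1}, in which compatibility is
replaced by taming in the presence of a global complex structure on
$f^*T\CP^{n-1}$. Gompf observes there that his construction of symplectic
forms applies to this variant as well.
\end{rem}

\end{document}
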